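# The stress-energy tensor and the split property: a converse to the quantum Noether theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the tensor product structure of quantum field theory from the local generation of translations, with no nuclearity or other phase-space assumption. In spacetime dimension $d\ge3$, a conformal net has the split property if and only if its translations are locally implementable. In particular, every conformal net with a stress-energy tensor is split. For a Poincaré covariant net with a stress-energy tensor obeying a logarithmic infrared bound, every inclusion of a double cone in a spacelike cone is split. Hence separated double cones generate the spatial tensor product, and the wedge algebras are hyperfinite. For locally covariant theories we obtain the minimal $C^*$-tensor product for separated diamonds in every spacetime.

## 1. Introduction

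### 1.1 Previous results

The algebras of spacelike separated regions generate a tensor product [Ro], but $C^*$-algebras have many tensor products. Brunetti, Fredenhagen, Imani and Rejzner [BFIR] ask which one occurs in quantum field theory. They show that it is the minimal one *if the split property is assumed*. For double cones $O\Subset\tilde O$, this property requires a type I factor between $\mathcal A(O)$ and $\mathcal A(\tilde O)$. The question left open is why it should hold.

The best results known to us are the following.

- The split property holds for free fields [Bu]. In general it follows from nuclearity conditions, which postulate bounds on the number of local states [BW, BDF, BDaL].
- It implies that translations can be implemented by local unitaries. This is the quantum Noether theorem of Buchholz, Doplicher and Longo [BDoL].
- In the converse direction, D'Antoni and Longo [DL] derive it from a local implementation of the flip of two copies of the theory. For free fields a Noether current provides one. For towers of free fields, Fewster [F2] relates nuclearity to energy inequalities.
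- Morinelli, Tanimoto and Weiner [MTW] prove that diffeomorphism covariant nets on the circle are split. They also construct a diffeomorphism covariant net on two-dimensional Minkowski space which is not.

We prove the converse of the Noether theorem in dimension $d\ge3$, completely for conformal nets and in a cone form for Poincaré covariant nets.

### 1.2 Setting

Throughout, $d\ge3$. Put $\|x\|=|x^0|+|\vec x|$ and $O_r=\{\|x\|<r\}$. A *double cone* is a Poincaré image of some $O_r$.

A *net* assigns von Neumann algebras $\mathcal A(O)\subset B(\mathcal H)$ to double cones. It is isotonous, local, and covariant under a continuous positive-energy representation $U$ of the proper orthochronous Poincaré group. The translation invariant unit vector $\Omega$ is unique up to a phase and is cyclic for each $\mathcal A(O)$.

We write $\omega=\langle\Omega,\cdot\,\Omega\rangle$, $\alpha_g=\operatorname{Ad}U(g)$, and $P_\Omega$ for the projection onto $\mathbb C\Omega$. The algebra of a wedge or spacelike cone is generated by the double cones compactly contained in it. An operator $a$ is *smooth* if $x\mapsto\alpha_x(a)$ is smooth in norm, and then $\partial_va=\frac d{dt}\alpha_{tv}(a)|_{t=0}$.

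A *stress-energy tensor* is a linear map $h\mapsto T(h)=\int T_{\mu\nu}h^{\mu\nu}$ from symmetric Schwartz tensors to operators on a dense domain $\mathcal D\ni\Omega$. We require $T(h)$ to be symmetric for real $h$, and we assume:

- **(T1)** The map $h\mapsto T(h)\Omega$ is continuous and Poincaré covariant, and $\partial^\mu T_{\mu\nu}\Omega=0$.
- **(T2)** If $h$ is real and supported in $O$, the closure of $T(h)$ is affiliated with $\mathcal A(O)$.
- **(T3)** Let $a$ be a smooth local operator and let $\chi\in C_c^\infty(\mathbb R)$ have integral $1$. If $f\in C_c^\infty(\mathbb R^{d-1})$ equals $1$ on a sufficiently large ball, then $i[T_{0\mu}(\chi\otimes f),a]=\partial_\mu a$ as forms on $\mathcal D$.

Self-adjointness, energy bounds and energy inequalities are not assumed.

Let $E_m$ be the spectral projection of the mass operator for the interval $(0,m]$, and let $f_0$ be a fixed Gaussian on $\mathbb R^d$. Our infrared condition is

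$$\|E_mT_{00}(f_0)\Omega\|=O(|\log m|^{-3})\qquad(m\to0).\tag{IR}$$

The left side always tends to zero, so (IR) only asks for a logarithmic rate. It allows massless particles, and it is automatic if there is a mass gap.

A net is *dilation covariant* if $U$ extends covariantly to the dilations, fixing $\Omega$. A *conformal net* is an additive net that is conformally covariant in the sense of [BGL]. We use the following facts from [BGL, Propositions 1.3 and 1.10, Theorem 2.3]. Such a net extends to the cylinder $\mathbb R\times S^{d-1}$, covariantly under the universal cover $G$ of $SO_0(2,d)$. Double cones, wedges and their causal complements in the cylinder lie in one $G$-orbit. For these regions $\mathcal A(O')=\mathcal A(O)'$.

### 1.3 New results

**Theorem A.** *Let $\mathcal A$ be a net with a stress-energy tensor. Assume either (IR) or dilation covariance. Then for all $r,\varepsilon>0$ and every spacelike vector $e$ there is a type I factor $\mathcal F$ with*

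$$\mathcal A(O_r)\subset\mathcal F\subset\bigvee_{t\ge0}\mathcal A\big(O_{r+\varepsilon(1+t)}+te\big).$$

*In particular, $\mathcal A(O)\subset\mathcal A(X)$ is split whenever $O$ is a double cone and $X\Supset O$ is a spacelike cone or a wedge.*

**Theorem B.** *For a conformal net the following are equivalent.*

1. *The inclusion $\mathcal A(O)\subset\mathcal A(\tilde O)$ is split for all double cones $O\Subset\tilde O$.*
2. *For all $O\Subset\tilde O$ and all sufficiently small $x$, some unitary in $\mathcal A(\tilde O)$ implements $\alpha_x$ on $\mathcal A(O)$.*
3. *Let $Q_1,Q_2$ be double cones based on balls in $\{x^0=0\}$ with disjoint closures. For all sufficiently small $x$ there is an isomorphism $\mathcal A(Q_1)\vee\mathcal A(Q_2)\to\mathcal A(Q_1+x)\vee\mathcal A(Q_2)$ equal to $\alpha_x$ on $\mathcal A(Q_1)$ and to the identity on $\mathcal A(Q_2)$.*

*All three hold if the net has a stress-energy tensor.*

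No continuity in $x$ is assumed in (2) or (3). The restriction $d\ge3$ is necessary, since the two-dimensional example of [MTW] satisfies (2) but not (1).

**Corollary C.** *Suppose the conclusion of Theorem A holds and $\dim\mathcal H>1$.*

1. *Let $Q_1,\dots,Q_n$ be double cones with spacelike separated closures. Suppose $n=2$, or that their bases lie in one hyperplane. Then multiplication extends to an isomorphism $\overline\bigotimes_i\mathcal A(Q_i)\cong\bigvee_i\mathcal A(Q_i)$.*
2. *The space $\mathcal H$ is separable, and each wedge algebra $\mathcal A(W)$ is the hyperfinite factor of type $\mathrm{III}_1$.*
3. *$C^*(\mathcal A(W),\mathcal A(W)')\cong\mathcal A(W)\otimes_{\min}\mathcal A(W)'$. Hence all Bell correlations between $W$ and $W'$ are limits of finite-dimensional tensor product correlations.*

Part (3) answers Tsirelson's problem affirmatively in this setting. For general commuting algebras the answer is negative [JNVWY]. Theorem D in Section 7 carries the results to the locally covariant framework of [BFIR].

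**Scope.** For non-conformal nets the outer region in Theorem A is unbounded. We do not prove that it can be replaced by a double cone, nor that (IR) can be dropped.

**Method.** As in [MTW], we connect the vacuum to a product state through a family of functionals. Their argument uses complex analysis and the Virasoro algebra. We instead move one region to infinity, or shrink it to a point, and show that the resulting path of states has finite length in norm. The decay needed for this comes from the non-amenability of the Lorentz group, which is where $d\ge3$ enters.

## 2. Two lemmas

For commuting von Neumann algebras $A,B\subset B(\mathcal H)$, consider two representations of $A\otimes_{\max}B$:

$$\pi(a\otimes b)=ab\ \text{ on }\mathcal H,\qquad \tau(a\otimes b)=a\otimes b\ \text{ on }\mathcal H\otimes\mathcal H .$$

The first lemma uses an analyticity argument in the style of Borchers [Bo].

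**Lemma 1.** *Let $(A,B)$ and $(A^+,B^+)$ be commuting pairs with $\alpha_x(A)\subset A^+$ and $\alpha_x(B)\subset B^+$ for all small $x$. Let $\Omega$ be cyclic for $A$, $B$ and $(A\vee B)'$. Suppose the representations $\pi^+,\tau^+$ of the larger pair are not disjoint. Then $\pi$ and $\tau$ are unitarily equivalent. In particular, there is a type I factor between $A$ and $B'$.*

*Proof.* Let $S:\mathcal H\to\mathcal H\otimes\mathcal H$ be a nonzero intertwiner from $\pi^+$ to $\tau^+$. By cyclicity, $S\Omega\ne0$ and $S^*(\Omega\otimes\Omega)\ne0$. Let $U_t$ be the time translations. For small $t$, the operator $(U_t\otimes U_t)SU_{-t}$ intertwines $\pi$ and $\tau$.

Let $z'$ project onto the closed span of the ranges of all intertwiners from $\pi$ to $\tau$. Let $z$ project onto the closed span of the ranges of their adjoints. For small $t$,

$$(1-z)U_tS^*=0,\qquad(1-z')(U_t\otimes U_t)S=0 .$$

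By positivity of the energy these identities hold for all $t$. Taking the mean over $t$ gives $(1-z)P_\Omega S^*=0$ and $(1-z')(P_\Omega\otimes P_\Omega)S=0$. Hence $z\Omega=\Omega$ and $z'(\Omega\otimes\Omega)=\Omega\otimes\Omega$.

The projections $z$ and $z'$ commute with $\pi$ and $\tau$ respectively, so both equal $1$. Thus $\pi$ and $\tau$ are quasi-equivalent. Both generate von Neumann algebras with a cyclic and separating vector, so the quasi-equivalence is implemented by a unitary $V:\mathcal H\to\mathcal H\otimes\mathcal H$. The required factor is $V^*(B(\mathcal H)\otimes1)V$. ∎

A boost $\Lambda$ of rapidity $\eta\ge0$ has *factor* $\lambda=e^\eta$. It satisfies

$$O_{r/\lambda}\subset\Lambda O_r\subset O_{\lambda r}.\tag{2.1}$$

With $dn$ the normalized measure on $S^{d-2}$, put

$$\Xi(\lambda)=\int(\cosh\eta-n_1\sinh\eta)^{-(d-2)/2}\,dn .$$

For $\lambda\ge2$ and $n_1=\cos\vartheta$, the bracket is at least a constant times $\lambda^{-1}+\lambda\vartheta^2$. Therefore

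$$\Xi(\lambda)\le C\lambda^{-\frac{d-2}2}\int_0^\pi\frac{\vartheta^{d-3}\,d\vartheta}{(\lambda^{-2}+\vartheta^2)^{(d-2)/2}}\le C'\lambda^{-\frac{d-2}2}\log\lambda .\tag{2.2}$$

The next lemma is a form of the Harish-Chandra bound for tempered representations (compare [CHH]). We give a direct proof.

**Lemma 2.** *Suppose the energy-momentum spectral measures of $\xi,\zeta\in\mathcal H$ are dominated by rotation invariant measures $\nu,\nu'$ on $\overline V_+\setminus\{0\}$, of total masses $|\nu|,|\nu'|$. Then for every boost $\Lambda$ with factor $\lambda$,*

$$|\langle\zeta,U(\Lambda)\xi\rangle|\le\Xi(\lambda)\sqrt{|\nu|\,|\nu'|}.$$

*Proof.* Put $q(p)=\big(p_0/(\Lambda^{-1}p)_0\big)^{(d-2)/4}$, and let $P$ be the energy-momentum operator. Then

$$|\langle\zeta,U(\Lambda)\xi\rangle|^2\le\|q(P)\zeta\|^2\,\|q(P)^{-1}U(\Lambda)\xi\|^2\le\int\Big(\frac{p_0}{(\Lambda^{-1}p)_0}\Big)^{\frac{d-2}2}d\nu'\int\Big(\frac{p_0}{(\Lambda p)_0}\Big)^{\frac{d-2}2}d\nu .$$

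The rotation average of either integrand is $\int(\cosh\eta-un_1\sinh\eta)^{-(d-2)/2}dn$, where $u=|\vec p|/p_0\le1$. This is an even convex function of $u\in[-1,1]$, so it is at most $\Xi(\lambda)$. ∎

## 3. The cost of a local translation

Let $O\Subset\tilde O$ and $v\in\mathbb R^d$. Call $\xi\in\mathcal H$ a *Ward vector* for $(v;O,\tilde O)$ if

$$\omega\big((\partial_va)\,b\big)=i\langle\xi,ab\,\Omega\rangle-i\langle\Omega,ab\,\xi\rangle\tag{3.1}$$

for all smooth $a\in\mathcal A(O)$ and all $b\in\mathcal A(\tilde O)'$.

This condition is real-linear in $(v,\xi)$. It persists when $O$ shrinks or $\tilde O$ grows. It is also covariant: $U(g)\xi$ is a Ward vector for $(g_*v;gO,g\tilde O)$, where $g_*$ is the linear part of $g$.

Suppose Ward vectors for $(v;O_r,O_R)$ exist for every $v$. Those for $v=0$ form a closed real subspace $Z$, and those for a given $v$ form a coset of $Z$. Let $\xi(v)$ be the element of least norm in this coset. It is real-linear in $v$ and covariant under rotations. Every other Ward vector $\zeta$ for $v$ satisfies

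$$\operatorname{Re}\langle\xi(v),\zeta\rangle=\|\xi(v)\|^2.\tag{3.2}$$

Taking $a=b=1$ in (3.1) shows that $\langle\Omega,\xi(v)\rangle$ is real. Since $\Omega\in Z$, it follows that $\xi(v)\perp\Omega$. Define the *cost*

$$c(r,R)=\Big(\sum_{\mu=0}^{d-1}\|\xi(e_\mu)\|^2\Big)^{1/2}.$$

It is nonincreasing in $R$.

**Lemma 3.** *If $c(r,R)$ is defined and $\lambda\ge1$, then*

$$c(r/\lambda,\lambda R)\le2(d-1)\,\lambda^{-1}\,\Xi(\lambda)\,c(r,R).$$

*Proof.* Let $\xi,c$ refer to $(r,R)$, and let $\xi',c'$ refer to $(r/\lambda,\lambda R)$. Take $\ell=e_0\pm e_j$, and let $\Lambda$ be the boost along the $j$-th axis with $\Lambda\ell=\lambda\ell$. By (2.1), $\lambda^{-1}U(\Lambda)\xi(\ell)$ is a Ward vector for $(\ell;O_{r/\lambda},O_{\lambda R})$.

The sum of the spectral measures of the $\xi(e_\mu)$ is rotation invariant and has mass $c^2$. Twice this sum dominates the spectral measure of $\xi(\ell)$. The same holds for $\xi'$. By (3.2) and Lemma 2,

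$$\|\xi'(\ell)\|^2=\lambda^{-1}\operatorname{Re}\langle\xi'(\ell),U(\Lambda)\xi(\ell)\rangle\le2\lambda^{-1}\Xi(\lambda)\,cc'.$$

The parallelogram law gives $c'^2\le\frac12\sum_{j,\pm}\|\xi'(e_0\pm e_j)\|^2$, and the claim follows. ∎

**Lemma 4.** *If there is a stress-energy tensor, then $c(r,R)$ is defined for all $r<R$. If (IR) holds, then*

$$c(r,2r)=O\big(r^{(d-4)/2}(\log r)^{-3}\big)\qquad(r\to\infty).$$

*Proof.* **Step 1: test tensors.** Choose $\delta>0$ with $r+4\delta<R$. Let $\chi$ be real, supported in $(-\delta,\delta)$, with integral $1$. Let $f$ be real, equal to $1$ for $|\vec x|\le r+2\delta$, and supported in $|\vec x|\le r+3\delta$. For each spatial index $j$ choose a spatial index $k\ne j$, and put

$$w_j=\partial_k(x^kf)\,e_j-\partial_j(x^kf)\,e_k .$$

This vector field is divergence free and equals $e_j$ for $|\vec x|<r+2\delta$.

Define symmetric tensors $h_j$ and $h_0$ by the following components, where $k,l$ now run over all spatial indices and the other components vanish:

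$$h_j^{0k}=h_j^{k0}=\tfrac12\chi\,w_j^k,\qquad h_0^{00}=\chi f,\qquad h_0^{kl}=\chi\big(\tfrac12(w^k_l+w^l_k)-f\delta^{kl}\big).$$

They are supported in $O_R$ and satisfy

$$\partial_\mu\partial_\nu h_j^{\mu\nu}=0,\qquad\partial_\mu\partial_\nu h_0^{\mu\nu}=\Box(\chi f).\tag{3.3}$$

The tensor $h_\mu$ differs from the test tensor in (T3) by one whose compact support is spacelike to $\overline{O_r}$. By a partition of unity, (T2) and locality, this difference does not contribute to commutators with $\mathcal A(O_r)$. Let $K$ be the closure of $T(h_\mu)$. For smooth $a\in\mathcal A(O_r)$ we obtain

$$\langle\Omega,(\partial_\mu a)\Psi\rangle=i\langle K\Omega,a\Psi\rangle-i\langle\Omega,aK\Psi\rangle,$$

first for $\Psi\in\mathcal D$, and then for all $\Psi$ in the domain of $K$. For $b\in\mathcal A(O_R)'$, (T2) allows $\Psi=b\Omega$ and gives $K\Psi=bK\Omega$. So $T(h_\mu)\Omega$ is a Ward vector for $(e_\mu;O_r,O_R)$, and so is its component orthogonal to $\Omega$.

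**Step 2: the two-point function.** By (T1), the two-point function has a Källén–Lehmann decomposition

$$\|(1-P_\Omega)T(h)\Omega\|^2=\int_{[0,\infty)}\rho(dm)\int_{p^2=m^2,\ p_0>0}W_m\big[L_p^{-1}\hat h(p)\big]\frac{d\vec p}{p_0}.$$

Here $L_p$ is a Lorentz transformation taking a reference momentum $k_m$ to $p$. The form $W_m$ is a positive semidefinite Hermitian form on symmetric tensors, invariant under the stabilizer of $k_m$. By conservation it vanishes on the tensors $k_m\otimes y+y\otimes k_m$.

*The massless part.* Write $k=k_0$. The null rotations fixing $k$ act unipotently on tensors, and isometrically on the quotient by the null space of $W_0$. Hence they act trivially on this quotient. So $W_0[u]$ is a sum of terms $|t_{\mu\nu}u^{\mu\nu}|^2$, where $t$ is symmetric, invariant under null rotations, and satisfies $tk=0$.

As an endomorphism, $t$ commutes with the generators $y\mapsto(v\cdot y)k-(k\cdot y)v$, where $v\cdot k=0$. This says

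$$-(k\cdot y)\,tv=(tv\cdot y)\,k\quad\text{for all }y.$$

Thus $tv=\kappa k$ with $\kappa=-\kappa$. So $t$ vanishes on $k^\perp$ and is a multiple of $k\otimes k$. The massless contribution therefore depends only on $p_\mu p_\nu\hat h^{\mu\nu}(p)$ on the light cone. By (3.3) it vanishes for our tensors and their rescalings.

*The massive part.* Take $k_m=(m,\vec0)$ and let $L_p$ be the pure boost. Then $W_m$ depends only on the spatial components. For spatial unit vectors $n$, the value $W_m[n\otimes n]$ is independent of $n$, and the tensors $n\otimes n$ span the spatial symmetric tensors. We may therefore normalize $\rho$ so that $W_m[n\otimes n]=m^4$. With a constant depending only on $d$,

$$W_m[L_p^{-1}u]\le Cp_0^4|u|^2,\qquad W_m[L_p^{-1}(e_0\otimes e_0)]=|\vec p|^4 .\tag{3.4}$$

Integrate the second identity over $1\le|\vec p|\le2$. Temperedness then shows that $\rho((0,m])$ is finite and polynomially bounded in $m$. Likewise, (IR) gives $\rho((0,m])=O(|\log m|^{-6})$ as $m\to0$.

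**Step 3: scaling.** We scale the time smearing together with the radius, as in [Re]. Fix the tensors $h_\mu$ for the radii $(1,2)$. Then $r^{-1}h_\mu(x/r)$ are tensors of the same kind for $(r,2r)$, with Fourier transforms $r^{d-1}\hat h_\mu(rp)$. By (3.4), for every $N$,

$$c(r,2r)^2\le Cr^{2d-2}\sum_\mu\int_{m>0}\rho(dm)\int p_0^3|\hat h_\mu(rp)|^2d\vec p\le C_Nr^{d-4}\int_{m>0}\frac{\rho(dm)}{(1+mr)^N}.$$

The range $m\le r^{-1/2}$ contributes $O((\log r)^{-6})$ to the last integral. For large $N$ the remaining range contributes $O(r^{-1})$. ∎

**Proposition 5.** *Under the hypotheses of Theorem A, $\int_{R_0}^\infty c(r,R)\,dR<\infty$ whenever $R_0>r$.*

*Proof.* The integrand is finite and nonincreasing. Put $R=2\lambda^2r$ with $\lambda\ge2$. By Lemma 3 and (2.2),

$$c(r,R)\le C\lambda^{-d/2}(\log\lambda)\,c(\lambda r,2\lambda r).$$

Under (IR), Lemma 4 gives $c(r,R)=O\big(R^{-1}(\log R)^{-2}\big)$.

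Under dilation covariance, the covariance of Ward vectors gives $c(\lambda r,2\lambda r)=\lambda^{-1}c(r,2r)$. Hence $c(r,R)=O\big(R^{-(d+2)/4}\log R\big)$. Both bounds are integrable for $d\ge3$. ∎

## 4. Proof of Theorem A

Decreasing $\varepsilon$ strengthens the statement, so assume $\varepsilon<|\vec e|-|e^0|$. For $0\le u<\varepsilon/4$ put

$$A_u=\mathcal A(O_{r+u}),\qquad B_u=\Big(\bigvee_{t\ge0}\mathcal A\big(O_{r+\varepsilon(1+t)-u}+te\big)\Big)'.$$

For every $t\ge0$, the algebras $\alpha_{te}(A_u)$ and $B_u$ commute. The algebra $B_u$ contains $\mathcal A(O_1-se)$ for large $s$. The commutant of $\alpha_{te}(A_u)\vee B_u$ contains the algebra of a small double cone just outside $O_{r+u}+te$. So $\Omega$ is cyclic for all these algebras.

If $u<u'$ and $\|x\|\le u'-u$, then $\alpha_x(A_u)\subset A_{u'}$ and $\alpha_x(B_u)\subset B_{u'}$. Hence the pairs $(\alpha_{te}(A_u),B_u)$ and $(\alpha_{te}(A_{u'}),B_{u'})$ satisfy the inclusion and cyclicity hypotheses of Lemma 1.

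**Step 1: a path of finite length.** Define states on $A_u\otimes_{\max}B_u$ by

$$\varphi_t(a\otimes b)=\omega(\alpha_{te}(a)\,b),\qquad t\ge0 .$$

We claim that for $t<t'$, with $|e|$ the Euclidean length,

$$\|\varphi_{t'}-\varphi_t\|\le2|e|\int_t^{t'}c\big(r+\tfrac\varepsilon3,\ r+\tfrac{2\varepsilon}3+\varepsilon s\big)\,ds .\tag{4.1}$$

Let $X=\sum a_i\otimes b_i$ be a finite sum. Let $f$ be a smooth probability density supported in $O_{\varepsilon/12}$, and put $a_i^f=\int f(y)\alpha_y(a_i)\,dy$. These are smooth elements of $\mathcal A(O_{r+\varepsilon/3})$.

The operator $X_s=\sum\alpha_{se}(a_i^f)b_i$ is an average of images of $X$ under representations of $A_u\otimes_{\max}B_u$. So $\|X_s\|\le\|X\|_{\max}$. Moreover, $B_u$ commutes with $\mathcal A(O_{r+2\varepsilon/3+\varepsilon s}+se)$. Equation (3.1), translated by $se$, therefore gives

$$\Big|\frac d{ds}\omega(X_s)\Big|\le2|e|\,c\big(r+\tfrac\varepsilon3,\ r+\tfrac{2\varepsilon}3+\varepsilon s\big)\,\|X\|_{\max}.$$

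Integrating and letting $f$ tend to the delta function proves (4.1).

By Proposition 5, $\varphi_t$ is norm continuous and converges in norm as $t\to\infty$. By spacelike clustering, its limit is $\omega\otimes\omega$.

**Step 2: a zero-one argument.** Let $z_u$ be the central support of $\omega\otimes\omega$ in the bidual of $A_u\otimes_{\max}B_u$, and put $p_u(t)=\varphi_t(z_u)$. By Step 1, $p_u$ is continuous on $[0,\infty)$ and tends to $1$.

We have $p_u(t)>0$ exactly when $\varphi_t$ and $\omega\otimes\omega$ are not disjoint. So Lemma 1 gives

$$u<u',\quad p_{u'}(t)>0\quad\Longrightarrow\quad p_u(t)=1 .$$

Consequently the relatively open sets $\{t\ge0:0<p_u(t)<1\}$, for $0<u<\varepsilon/4$, are pairwise disjoint. There are uncountably many values of $u$, so one of these sets is empty. For that $u$, continuity forces $p_u\equiv1$.

In particular $p_u(0)>0$. Lemma 1 now gives a type I factor between $A_0$ and $B_0'$, which is the first assertion.

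For the second assertion, use Poincaré covariance to assume $O=O_r$. Choose $e$ in the interior of the cone of directions of $X$. For small $\varepsilon$, all the double cones $O_{r+\varepsilon(1+t)}+te$ are compactly contained in $X$. ∎

## 5. Proof of Theorem B

Conditions (2) and (3) supply no generators and no quantitative bounds. We replace Lemma 3 by a nonlinear estimate that improves under iteration.

Let $N$ be a von Neumann algebra with cyclic and separating vector $\Omega$, and let $\psi$ be a normal state on $N$. The *Bures distance* of $\omega$ and $\psi$ is

$$\beta=\inf\{\|\Psi-\Omega\|:\Psi\in\mathcal H\text{ represents }\psi\}.$$

We use the following standard facts [Ar, Al]. The distance is symmetric in the two states and invariant under isomorphisms. It satisfies

$$\beta^2\le\|\psi-\omega\|\le2\beta,\qquad(1-\beta^2/2)^2=\inf_x\ \omega(x)\psi(x^{-1}),$$

where $x$ runs over the positive invertible elements of $N$. Approximating $x$ by elements with finite spectrum and using the Cauchy–Schwarz inequality gives

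$$\beta^2\le\sup\sum_i\Big(\sqrt{\omega(E_i)}-\sqrt{\psi(E_i)}\Big)^2.\tag{5.1}$$

The supremum runs over finite partitions of $1$ into projections $E_i\in N$.

For $r<R$ put $N(r,R)=\mathcal A(O_r)\vee\mathcal A(O_R)'$. The vector $\Omega$ is cyclic and separating for this algebra.

In a dilation covariant net, let $D_s$ be the unitary implementing $x\mapsto sx$, and put $\delta_s=\operatorname{Ad}D_s$. Then $D_s\to P_\Omega$ weakly as $s\to0$. Indeed, if $\xi$ and $\zeta$ have energy in a compact subset of $(0,\infty)$, then $\zeta$ and $D_s\xi$ have disjoint energy supports for small $s$.

**Proposition 6.** *Let $\mathcal A$ be dilation covariant and let $r<R$. Suppose that for one $s\in(0,1)$ there is an isomorphism $\theta:N(r,R)\to N(sr,R)$ equal to $\delta_s$ on $\mathcal A(O_r)$ and to the identity on $\mathcal A(O_R)'$. Then $\mathcal A(O_{r'})\subset\mathcal A(O_{R'})$ is split for all $r'<r$ and $R'>R$.*

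*Proof.* Define normal states $\psi=\omega\circ\theta$ on $N(r,R)$ and $\psi'=\omega\circ\theta^{-1}$ on $N(sr,R)$.

Let $r_1\le r$ and $R_1\ge R$. Then $\theta$ maps $N(r_1,R_1)$ onto $N(sr_1,R_1)$. Let $\beta(r_1,R_1)$ be the Bures distance of $\omega$ and $\psi$ on $N(r_1,R_1)$. It equals the Bures distance of $\omega$ and $\psi'$ on $N(sr_1,R_1)$.

Let $g$ be a Lorentz transformation or a dilation with $gO_{r_1}\subset O_r$ and $gO_{R_1}\supset O_R$. Checking on generators shows that $\theta\alpha_g=\alpha_g\theta$ on $N(r_1,R_1)$. Hence

$$\psi\circ\alpha_g=\psi\ \text{ on }N(r_1,R_1),\qquad\psi'\circ\alpha_g=\psi'\ \text{ on }N(sr_1,R_1).\tag{5.2}$$

**Step 1: $\beta(r/\lambda,\lambda R)\to0$ as $\lambda\to\infty$.** The algebra $N_\infty=\bigcap_\lambda N(r/\lambda,\lambda R)$ is dilation invariant. By (5.2), so is the restriction of $\psi$ to it.

For $X\in N_\infty$ we have $\delta_t(X)\Omega\to\omega(X)\Omega$ weakly as $t\to0$. Since $\Omega$ is separating, $\delta_t(X)\to\omega(X)1$ ultraweakly. So $\psi=\omega$ on $N_\infty$.

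If $X_\lambda$ lies in the unit ball of $N(r/\lambda,\lambda R)$, every ultraweak cluster point as $\lambda\to\infty$ lies in $N_\infty$. Hence the norm of $\psi-\omega$ on $N(r/\lambda,\lambda R)$ tends to zero, and so does the Bures distance.

**Step 2: contraction.** Write $\beta=\beta(r_1,R_1)$ and $\kappa=\beta^2+2\Xi(\lambda)\beta$. We show that

$$\beta(r_1/\lambda,\lambda R_1)\le\sqrt2\,\kappa .\tag{5.3}$$

Let $\Psi$ represent $\psi$ on $N(r_1,R_1)$, and write $\Psi=z\Omega+\zeta$ with $z\in\mathbb C$ and $\zeta\perp\Omega$. Then $|z|^2=1-\|\zeta\|^2$ and $\|\zeta\|\le\|\Psi-\Omega\|$.

Let $0\le X\in N(r_1/\lambda,\lambda R_1)$. Let $g=k\Lambda k'$, where $k,k'$ are rotations and $\Lambda$ is a boost with factor $\lambda$. By (2.1), $\alpha_g(X)\in N(r_1,R_1)$. Using (5.2) and dropping the nonnegative term $\langle\zeta,\alpha_g(X)\zeta\rangle$, we get

$$\psi(X)=\langle\Psi,\alpha_g(X)\Psi\rangle\ge|z|^2\omega(X)+2\operatorname{Re}\,z\langle\zeta,U(g)X\Omega\rangle .$$

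Average over $k$ and $k'$. The last inner product becomes $\langle\Pi\zeta,U(\Lambda)\Pi X\Omega\rangle$, where $\Pi$ projects onto the rotation invariant vectors in $\Omega^\perp$. By Lemma 2 its modulus is at most $\Xi(\lambda)\|\zeta\|\,\|X\Omega\|$. Since $\omega(X)\le\|X\Omega\|$, taking the infimum over $\Psi$ gives

$$(\omega-\psi)(X)\le\kappa\,\omega(X^2)^{1/2}.\tag{5.4}$$

The same argument applies to $\psi'$ on $N(sr_1,R_1)$ and the positive operator $\theta(X)$. It gives

$$(\psi-\omega)(X)\le\kappa\,\psi(X^2)^{1/2}.\tag{5.5}$$

Now let $(E_i)$ be a finite partition of $1$ into projections in $N(r_1/\lambda,\lambda R_1)$. Put $p_i=\omega(E_i)$ and $q_i=\psi(E_i)$. For $X=\sum_{p_i>q_i}(1-q_i/p_i)E_i$ we have

$$(\omega-\psi)(X)=\omega(X^2)=\sum_{p_i>q_i}\frac{(p_i-q_i)^2}{p_i}.$$

By (5.4) this sum is at most $\kappa^2$. Likewise (5.5) gives $\sum_{q_i>p_i}(p_i-q_i)^2/q_i\le\kappa^2$. Since $(\sqrt p-\sqrt q)^2\le(p-q)^2/\max(p,q)$, inequality (5.1) yields (5.3).

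**Step 3: summation.** By (2.2), choose $\lambda_0$ with $\Xi(\lambda_0)\le1/16$. Once $\beta\le1/8$, each application of (5.3) with $\lambda=\lambda_0$ at least halves $\beta$. By Step 1 and monotonicity, $\beta(r/\lambda,\lambda R)=O(\lambda^{-\gamma})$ for some $\gamma>0$.

The map $\theta$ sends $N(r,R)$ into itself, so its powers are defined. Using (5.2) for the dilation by $s^{-n/2}$,

$$\|\omega\circ\theta^{n+1}-\omega\circ\theta^n\|\le2\beta(s^nr,R)=2\beta(s^{n/2}r,s^{-n/2}R)=O(s^{\gamma n/2}).$$

Thus $\omega\circ\theta^n$ converges in norm to a normal state on $N(r,R)$. For $a\in\mathcal A(O_r)$ and $b\in\mathcal A(O_R)'$, its value on $ab$ is

$$\lim_n\langle b^*\Omega,D_{s^n}a\Omega\rangle=\omega(a)\omega(b).$$

So $\pi$ and $\tau$ are not disjoint for the pair $(\mathcal A(O_r),\mathcal A(O_R)')$. Lemma 1 finishes the proof. ∎

*Proof of Theorem B.* The implication (1)⇒(2) is the quantum Noether theorem [BDoL]. For (2)⇒(3), take $\tilde O\Supset Q_1$ spacelike to $Q_2$ and conjugate by the local unitary.

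Assume (3). Call $g\in G$ *admissible* for a pair $\mathsf Q=(Q_1,Q_2)$ of spacelike separated double cones in the cylinder if $\alpha_g$ on $\mathcal A(Q_1)$ and the identity on $\mathcal A(Q_2)$ extend to an isomorphism

$$\mathcal A(Q_1)\vee\mathcal A(Q_2)\to\mathcal A(gQ_1)\vee\mathcal A(Q_2).$$

Three rules are immediate.

- (a) Admissibility passes to smaller pairs.
- (b) If $g$ is admissible for $\mathsf Q$, then $hgh^{-1}$ is admissible for $h\mathsf Q$.
- (c) If $g$ is admissible for $(Q_1,Q_2)$ and $g'$ for $(gQ_1,Q_2)$, then $g'g$ is admissible for $(Q_1,Q_2)$.

Let $\mathsf Q$ be a pair as in (3), and choose slightly larger pairs $\mathsf Q\Subset\mathsf Q^+\Subset\mathsf Q^{++}$ of the same kind. For $h$ in some neighbourhood $\mathcal U$ of $1\in G$ we have $\mathsf Q^+\subset h\mathsf Q^{++}$. By (3), (a) and (b), the conjugates of small translations by such $h$ are admissible for $\mathsf Q^+$.

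The conjugates of the translation generators by elements of $\mathcal U$ span a nonzero ideal of $\mathfrak{so}(2,d)$, because the adjoint action is analytic. This Lie algebra is simple, so we can choose a basis $Y_1,\dots,Y_n$ of it among these conjugates. By (a) and (c), the products $e^{t_1Y_1}\cdots e^{t_nY_n}$ are admissible for $\mathsf Q$ when all $t_j$ are small. These products fill a neighbourhood of $1$ in $G$.

Now let $r<R$. In the cylinder, $O_r$ and $O_R'$ are based on caps of the time-zero sphere with disjoint closures. Rotate the sphere so that a point between the caps goes to the point at infinity. This turns $(O_r,O_R')$ into a pair as in (3). By (b), all dilations close to $1$ are admissible for $(O_r,O_R')$.

Since $\mathcal A(O_R')=\mathcal A(O_R)'$, Proposition 6 applies. The radii were arbitrary, so all concentric inclusions are split. Any inclusion $O\Subset\tilde O$ becomes $O\subset O_r\Subset O_R=\tilde O$ after a Poincaré transformation. This proves (1).

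Finally, suppose there is a stress-energy tensor, and let $O\Subset\tilde O$. Choose $g\in G$ such that $g\tilde O$ is a wedge $W$. Then $gO$ is relatively compact in $W$, so it lies in a double cone compactly contained in $W$. The dilation covariant case of Theorem A gives (1). ∎

## 6. Proof of Corollary C

(1) Two double cones with spacelike separated closures are compactly contained in opposite wedges [TW]. Theorem A then gives a type I factor containing $\mathcal A(Q_1)$ and commuting with $\mathcal A(Q_2)$.

Suppose instead that the bases are balls in one hyperplane, with centres $y_i$ and radii $r_i$. Choose a unit vector $e$ along the hyperplane, and number the balls so that $y_1$ lies furthest in direction $e$. For $j>1$, $t\ge0$ and small $\varepsilon$,

$$|y_1+te-y_j|\ge\sqrt{|y_1-y_j|^2+t^2}\ge r_1+r_j+\varepsilon(1+t).$$

So the factor of Theorem A contains $\mathcal A(Q_1)$ and commutes with all the other $\mathcal A(Q_j)$. Induction on $n$ gives the claim.

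(2) The vector $\Omega$ is cyclic and separating for a type I factor, so $\mathcal H$ is separable. The algebra $\mathcal A(W)$ is a factor of type $\mathrm{III}_1$ [Dr, Lo].

Exhaust $W$ by increasing double cones $Q_n\Subset W$. Theorem A gives type I factors $\mathcal F_n$ with $\mathcal A(Q_n)\subset\mathcal F_n\subset\mathcal A(W)$. Hence every finite subset of $\mathcal A(W)$ can be approximated $*$-strongly inside a finite-dimensional subalgebra of $\mathcal A(W)$. For properly infinite algebras with separable predual, this is equivalent to hyperfiniteness [EW]. The hyperfinite $\mathrm{III}_1$ factor is unique [Ha].

(3) A hyperfinite factor is semidiscrete, so together with its commutant it generates the minimal tensor product [Co, EL]. Correlations given by states on a minimal tensor product are limits of finite-dimensional ones [Fr]. ∎

## 7. Locally covariant theories

Let $\mathfrak A$ be a functor from globally hyperbolic $d$-dimensional spacetimes to unital $C^*$-algebras satisfying Einstein causality and the time-slice axiom. These are axioms 1–4 of [BFIR].

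Assume that the algebra of Minkowski space has a vacuum state $\omega$ with faithful GNS representation $\pi_0$. Assume also that $\mathcal A(O)=\pi_0(\mathfrak A(O))''$, with the Poincaré action induced by the functor, is a net in our sense.

We say that $\omega$ lies in a *locally quasi-equivalent state space* [BFV, F1] if it belongs to a family of sets of states $\mathcal S(M)$ with two properties:

- Cauchy embeddings, that is, embeddings whose image contains a Cauchy surface, induce bijections between these sets.
- The GNS representations of any two states in $\mathcal S(M)$ are quasi-equivalent on the algebras of relatively compact regions.

**Theorem D.** *Assume one of the following.*

- *(a) $\mathcal A$ satisfies the hypotheses of Theorem A.*
- *(b) $\mathcal A$ is conformal, and $\omega$ lies in a locally quasi-equivalent state space.*

*Let $M$ be any spacetime, and let $S_1,\dots,S_n$ be disjoint smoothly embedded closed $(d-1)$-discs in a smooth spacelike Cauchy surface $\Sigma$. Then the algebras of the domains of dependence $D(\operatorname{int}S_i)$ generate their minimal $C^*$-tensor product in $\mathfrak A(M)$. In case (b), $\mathcal A$ also has the split property.*

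Case (b) assumes no stress-energy tensor. The proof uses the standard spacetime deformation method, as in [F1].

*Proof.* **Step 1: (b) implies the split property.** We verify condition (3) of Theorem B. Choose slightly larger concentric double cones $Q_i^+\Supset Q_i$ whose closed bases are still disjoint. Let $f\in C_c^\infty(\mathbb R^{d-1})$ equal $1$ near the first base and $0$ near the second. For small $x$, the map $\phi(y)=y+f(\vec y)\,x$ is a diffeomorphism of $\mathbb R^d$.

Let $\chi(y^0)$ increase from $0$ for $y^0\le\delta$ to $1$ for $y^0\ge2\delta$. With $\mathsf g_0$ the Minkowski metric, put

$$\mathsf g=(1-\chi)\,\mathsf g_0+\chi\,\phi^*\mathsf g_0 .$$

For small $x$ this metric is uniformly close to $\mathsf g_0$, so the constant-time slices are Cauchy surfaces. The regions $\{y^0<\delta\}$ and $\{y^0>2\delta\}$ have Cauchy embeddings into Minkowski space, by the inclusion and by $\phi$ respectively. Passing from the first region to the second through $(\mathbb R^d,\mathsf g)$, the time-slice axiom gives an automorphism $\gamma$ of the Minkowski algebra.

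Near $\overline{Q_i^+}$ we have $\mathsf g=\mathsf g_0$. The map $\phi$ is translation by $x$ on $Q_1^+$ and the identity on $Q_2^+$. For small $\delta$, the time-slice axiom inside $Q_i^+$ places $\mathfrak A(Q_i)$ in the algebras of both $Q_i^+\cap\{y^0<\delta\}$ and $Q_i^+\cap\{y^0>2\delta\}$. So $\gamma$ is translation by $x$ on $\mathfrak A(Q_1)$ and the identity on $\mathfrak A(Q_2)$.

The state $\omega\circ\gamma$ belongs to the state space. Hence $\pi_0\circ\gamma$ is locally quasi-equivalent to $\pi_0$, and $\gamma$ extends to the isomorphism required in (3). By Theorem B, $\mathcal A$ is split. In particular, the conclusion of Theorem A holds in both cases (a) and (b).

**Step 2: transport to $M$.** By [BS], write $M=\mathbb R\times\Sigma$ with metric $\mathsf g=b\,dt^2-h_t$, where all slices are Cauchy surfaces and $\Sigma=\{t=0\}$.

The manifold $\Sigma$ is connected and has dimension at least $2$. By the disc theorem [Hi, Chapter 8], there is an oriented chart $y$ onto $\mathbb R^{d-1}$ in which the $S_i$ are disjoint round balls. Choose slightly larger open balls $S_i^+$ with disjoint closures, and an open ball $S$ containing all these closures.

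Let $\chi_1$ be a cutoff supported in $(1,4)$ and equal to $1$ on $[2,3]$. Let $\chi_2$ be a cutoff compactly supported in the chart and equal to $1$ near $\overline S$. Put $\chi=\chi_1(t/\delta)\chi_2(y)$ and

$$\mathsf g_\delta=(1-\chi)\,\mathsf g+\chi\,(dt^2-dy^2).$$

This metric equals $\mathsf g$ outside a compact set, and $t$ is a temporal function for it. So its slices are still Cauchy surfaces. Call the resulting spacetime $M_\delta$.

The common slab $\{|t|<\delta\}$ identifies $\mathfrak A(M)$ with $\mathfrak A(M_\delta)$, and identifies the algebras of the diamonds over the $S_i$. On compact sets the coordinate speed of light of $\mathsf g_\delta$ is bounded uniformly in $\delta$. For small $\delta$, these diamonds therefore lie in the diamonds over $\{5\delta/2\}\times S_i^+$.

By the time-slice axiom, the algebras of the latter diamonds are generated inside the region

$$D\big(\{5\delta/2\}\times S\big)\cap\{2\delta<t<3\delta\}.$$

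This region is flat and also embeds admissibly in Minkowski space. There these algebras become those of the double cones based on the $S_i^+$. By Corollary C(1) and the faithfulness of $\pi_0$, they generate their minimal tensor product. The minimal norm restricts to the minimal norm on subalgebras, which proves the theorem. ∎
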